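\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\STD}{STD}
\DeclareMathOperator{\SEP}{SEP}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Unconditional structure in Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B03; Secondary 46B07, 46B42, 46B85}
\keywords{Lipschitz-free spaces, Banach lattices, local unconditional structure, random trees.}

\begin{abstract}
We show that the stochastic tree distortion of a finite metric space is at most a fixed power of the local unconditional constant of its Lipschitz-free space. The same holds for all uniformly discrete spaces, and for all spaces whose balls have finite separation modulus. The free space over such a space is isomorphic to a Banach lattice only if it is isomorphic to an $L_1$-space.
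\end{abstract}
\maketitle

\section{Introduction}

Given a metric space $M$ with a base point $0$, let $\Lip_0(M)$ be the Banach space of real Lipschitz functions vanishing at $0$, normed by the Lipschitz constant. The point evaluations span a predual $\F(M)$, called the Lipschitz-free space, or transportation cost space, over $M$.

Godard \cite{God} proved that the free space of a tree is an $L_1$-space. Averaging over random trees gives many more examples up to isomorphism, among them all hyperbolic groups \cite{Gar} and some spaces of infinite Nagata dimension \cite{AM}. Baudier and Schlumprecht asked whether random trees account for all free spaces isomorphic to $\ell_1$ (see \cite[Question 1.2]{MT} and \cite{AM}). On the negative side, $\F(\mathbb Z^2)$ does not embed into $L_1$ \cite{NS}, and spaces of smooth functions of several variables have no local unconditional structure \cite{KS}. These two results rest on Euclidean harmonic analysis.

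We consider the broader problem of deciding which Banach lattices can be isomorphic to a free space. Write $\chi$ for the local unconditional constant and $\STD$ for the stochastic tree distortion. Our main result, Theorem \ref{main}, is that
\[
\tfrac18\,\chi(\F(M))\le \STD(M)\le \big(2\chi(\F(M))\big)^C
\]
for every finite metric space $M$, with $C$ an absolute constant. Neither the cardinality nor any notion of dimension enters. The inequalities hold whenever the bounded subsets of $M$ have finite separation modulus, with no uniformity required. This covers every uniformly discrete space, hence all graphs and all finitely generated groups, as well as every space of finite Nagata dimension. For all these spaces the problem is settled: the only lattices that occur are $L_1$-spaces, and they come from random trees. We do not know how to remove the hypothesis on bounded subsets altogether.

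The proof has two halves. In Section 3 we construct random partitions whose quality depends on $\STD$ only through its logarithm. In Sections 4 and 5 we turn random partitions into random trees at a polynomial cost. Together these give an inequality for $\STD$ which improves itself.

\section{Preliminaries}

In this section we define the three parameters involved and express unconditionality in terms of cuts. Balls are closed, and $C$ denotes absolute constants which may change from line to line. A set \emph{separates} two points if it contains exactly one of them. A partition separates them if one of its members does.

\begin{defn}
For a Banach space $E$, let $\chi(E)$ be the infimum of those $K\ge1$ such that the inclusion of each finite-dimensional subspace into $E$ factors, with product of norms at most $K$, through a finite-dimensional space with a $1$-unconditional basis. We say that $E$ has \emph{local unconditional structure} if $\chi(E)<\infty$.
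\end{defn}

This notion is due to Gordon and Lewis \cite{GL}. Complemented subspaces of Banach lattices have it, and $E$ has it if and only if $E^*$ does \cite[Chapter 17]{DJT}.

\begin{defn}
A \emph{dominating tree} on a finite metric space $(X,d)$ is a metric $\tau\ge d$ induced by a map of $X$ into a weighted tree. Let $\STD(X)$ be the infimum of those $D\ge1$ for which some random dominating tree satisfies $\E\tau\le Dd$.

The \emph{separation modulus} $\SEP(X)$ is the least $\sigma\ge1$ such that, for every $r>0$, some random partition of $X$ into sets of diameter at most $r$ separates each pair $x,y$ with probability at most $\sigma d(x,y)/r$.

For an infinite space, both parameters are the suprema over its finite subsets.
\end{defn}

These parameters go back to \cite{AKPW,Bar}. Finite Nagata dimension implies finite separation modulus (see \cite{AM}). Two dominating trees on sets having exactly one point in common can be glued at that point into a dominating tree on the union. The next statement is well known.

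\begin{prop}\label{easy}
If $\STD(M)\le D$, then $\Lip_0(M)$ is $8D$-injective and $\chi(\F(M))\le 8D$.
\end{prop}

\begin{proof}
Let $X\ni0$ be finite and $D'>D$. By Gupta's theorem \cite{Gup}, vertices outside $X$ can be removed from a dominating tree at the cost of a factor $8$. So there are dominating trees $\tau_i$ with vertex set $X$ and probabilities $p_i$ with $\sum p_i\tau_i\le 8D'd$. Each $\F(X,\tau_i)$ is isometric to $\ell_1^{|X|-1}$ \cite{God}. The maps $m\mapsto(p_im)_i$ and $(m_i)\mapsto\sum m_i$ factor the identity of $\F(X)$ through the $\ell_1$-sum of these spaces with constant $8D'$. Both claims follow by letting $X$ increase, using pointwise compactness for the first and density for the second.
\end{proof}

\begin{lem}\label{cuts}
Let $K>\chi(\F(M))$, let $X\subset M$ be finite and let $o\in X$. There are finitely many sets $S_j\subset X\setminus\{o\}$ and finitely supported measures $h_j$ on $M$, of total mass zero, such that for every Lipschitz function $f$ on $M$ and all $x,y\in X$,
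\begin{gather}
f(x)-f(o)=\sum_{j:\,x\in S_j}h_j(f),\label{id}\\
N_{xy}(f):=\sum_{j:\,S_j\text{ separates }x,y}|h_j(f)|\le K\Lip(f)\,d(x,y).\label{unc}
\end{gather}
\end{lem}

\begin{proof}
Take $o$ as base point and factor the inclusion $\F(X)\to\F(M)$ with a constant $K'<K$. This gives functions $g_i$ on $X$ vanishing at $o$ and vectors $m_i\in\F(M)$ such that $\delta_x=\sum g_i(x)m_i$ and
\[
\sum_i|g_i(x)-g_i(y)|\,|m_i(f)|\le K'\Lip(f)\,d(x,y).
\]
Approximate the $m_i$ by finitely supported vectors, and correct the error at each $x\ne o$ by one more term with $g=1_{\{x\}}$. For a good enough approximation the inequality holds with $K$.

Now write each $g_i$ as $\sum c_S1_S$, using the level sets $\{g_i\ge t\}$ for $t>0$ and $\{g_i\le t\}$ for $t<0$. Then $\sum|c_S||1_S(x)-1_S(y)|=|g_i(x)-g_i(y)|$, so the pairs $(S,c_Sm_i)$ are as required.
\end{proof}

The point $o$ can be changed by replacing some pairs $(S_j,h_j)$ with $(X\setminus S_j,-h_j)$. This leaves $N_{xy}$ unchanged.

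Call a finite space \emph{$(r,s)$-decomposable} if it has a random partition into sets of diameter at most $r$ which separates each pair at distance at most $s$ with probability at most $1/10$. An \emph{$(r,s)$-family} is a random family of subsets of diameter at most $r$, at mutual distances greater than $s$, which covers each point with probability at least $1/2$. This is a form of the metric sparsification property of \cite{CTWY}. Part (2) below is the usual passage from padded to separating partitions, due to Lee and Naor.

\begin{lem}\label{fam}
Let $X$ be a finite metric space.

\textup{(1)} If $X$ is $(r,s)$-decomposable and $(s,s')$-decomposable, it has an $(r,s')$-family. In particular, if $\SEP(X)\le\sigma$, it has a $(100\sigma^2s,s)$-family for every $s>0$.

\textup{(2)} If $X$ has an $(r,s)$-family, some random partition into sets of diameter at most $r+s$ separates each pair $x,y$ with probability at most $8d(x,y)/s$.
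\end{lem}

\begin{proof}
(1) Choose a point in each member of the second partition, and let $p_x$ be the law of the point chosen in the member containing $x$. Then $p_x$ is carried by $B(x,s)$, and $|p_x(S)-p_y(S)|\le1/10$ for all $S$ when $d(x,y)\le s'$. Replace each member $Q$ of the first partition by $\{x\in Q:p_x(Q)\ge2/3\}$. These sets are more than $s'$ apart. If $Q$ is the member containing $x$, then $\E\,p_x(X\setminus Q)\le1/10$, so $x$ is discarded with probability at most $3/10$.

(2) In independent rounds, sample the family and enlarge its members by a common radius, uniform in $[0,s/4]$. Assign each point to the first enlarged set containing it. We may assume $d(x,y)\le s/8$. In a given round, at least one of $x,y$ is covered with probability at least $1/2$, and exactly one is covered with probability at most $4d(x,y)/s$. If both are covered, they lie in the same set.
\end{proof}

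\section{Random partitions from unconditionality}

In this section we attach to each point a probability measure which is concentrated near that point and varies slowly with it. The measure minimizes a variational problem for Pietsch measures, and its stability comes from interpolation.

\begin{prop}\label{pietsch}
Let $K>\chi(\F(M))$. Let $X\subset M$ be finite with $\diam X\le D$, let $0<r\le D$, and suppose that $\STD(\{y\in M:d(y,X)\le2r\})\le\gamma$. Then $X$ is $(6r,s)$-decomposable with
\[
s=\frac{r}{CK\log(2K\gamma D/r)}.
\]
\end{prop}

\begin{proof}
Rescale so that $r=1$. Take $o$ and $(S_j,h_j)$ from Lemma \ref{cuts}, and put $J_x=\{j:x\in S_j\}$.

\emph{Step 1: Pietsch measures.}
Let $Y$ be the union of $X$ and the supports of the $h_j$, and let $Y'=\{y\in Y:d(y,X)\le2\}$. By McShane's extension theorem, \eqref{unc} applies to functions defined only on $Y$. Let $\Omega$ consist of the points $p\in Y'$ and the pairs $(p,q)\in Y'\times Y'$ with $0<d(p,q)\le1$. In both cases we set $d(x,\omega)=d(x,p)$. For a function $f$ on $Y'$, define $\nabla f\in\ell_\infty(\Omega)$ by
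\[
\nabla f(p)=f(p),\qquad \nabla f(p,q)=\frac{f(p)-f(q)}{d(p,q)}.
\]
Then $\Lip(f)\le2\|\nabla f\|_\infty$. By Proposition \ref{easy}, the map $\nabla f\mapsto f-f(o)$ extends to an operator $I$ of norm at most $16\gamma$ from $\ell_\infty(\Omega)$ into the Lipschitz functions on $Y'$ vanishing at $o$. Let $\psi=\min(1,(2-d(\cdot,X))_+)$ and
\[
H_j(\theta)=h_j\big(\psi\cdot(\theta(o)+I\theta)\big),
\]
the product being extended by zero to $Y$. This product has Lipschitz constant at most $C\gamma D\|\theta\|_\infty$. Hence $\sum_{j\in J_x}|H_j(\theta)|\le CK\gamma D^2\|\theta\|_\infty$.

By Grothendieck's theorem, an operator from $\ell_\infty(\Omega)$ to $\ell_1$ has $2$-summing norm at most an absolute multiple of its norm \cite{DJT}. So there are probability measures $\pi_x$ on $\Omega$ such that
\begin{equation}\label{groth}
\sum_{j\in J_x}|H_j(\theta)|\le G\|\theta\|_{L_2(\pi_x)},\qquad G=CK\gamma D^2 .
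\end{equation}
After increasing $C$ we may allow $\theta$ to be complex, as we do from now on.

\emph{Step 2: the variational problem.}
Put $\eps=10^{-4}$, $T=\log(G^3/\eps)$ and $k_x(\omega)=\exp(-2T(d(x,\omega)-2)_+)$. For a nonnegative family $\alpha=(\alpha_j)$ let
\[
\|\alpha\|=\sup\Big\{\sum\alpha_j|h_j(f)|:\Lip(f)\le1\Big\}.
\]
Until Step 5 we only consider points $x\in X$ with $d(x,o)\ge1$. A positive measure $\mu$ on $\Omega$ and a vector $\alpha\in[0,T]^{J_x}$ form a \emph{feasible pair} for $x$ if
\[
\sum_{j\in J_x}e^{-\alpha_j}|H_j(\theta)|\le\|\theta\|_{L_2(\mu)}\quad\text{for all }\theta .
\]
Over these pairs we minimize
\[
\Phi_x(\mu,\alpha)=\log\int k_x\,d\mu+3\|\alpha\| .
\]
The pair $(G^2\pi_x,0)$ is feasible and gives a value at most $2\log G$.

For a lower bound, let $b=(1-d(x,\cdot))_+$. Then $H_j(\nabla b)=h_j(b)$ and $|\nabla b|^2\le k_x$. By \eqref{id}, $W=\sum_{J_x}|h_j(b)|\ge1$. For a feasible pair, Jensen's inequality gives
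\[
\Big(\int k_x\,d\mu\Big)^{1/2}\ge\sum_{J_x}e^{-\alpha_j}|h_j(b)|\ge We^{-\|\alpha\|/W}\ge e^{-\|\alpha\|}.
\]
Thus $\Phi_x\ge\|\alpha\|$. By compactness there is a minimizer $(\mu_x,\alpha_x)$, with value $\Phi_x^*$. It satisfies $\|\alpha_x\|\le2\log G$, so $m_x=\int k_x\,d\mu_x\ge G^{-4}$. Consequently
\begin{equation}\label{cheap}
(1+1/\eps)e^{-2T}G^2\le2\eps m_x .
\end{equation}
Let $p_x$ be the probability measure $k_x\mu_x/m_x$.

\emph{Step 3: concentration.}
Let $\Omega_x=\{\omega:d(x,\omega)\le3\}$. Split $\theta$ along $\Omega_x$, apply \eqref{groth} to the outer part, and use $(a+b)^2\le(1+\eps)a^2+(1+1/\eps)b^2$. This shows that the measure
\[
(1+\eps)\mu_x|_{\Omega_x}+(1+1/\eps)G^2\pi_x|_{\Omega\setminus\Omega_x}
\]
forms a feasible pair with $\alpha_x$. Since $k_x\le e^{-2T}$ off $\Omega_x$, minimality and \eqref{cheap} give $1\le(1+\eps)p_x(\Omega_x)+2\eps$. Hence $p_x(\Omega_x)\ge1-3\eps$.

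\emph{Step 4: stability.}
Suppose that $d(x,y)\le\eps/(KT)$. Define $\alpha'$ to be $\alpha_x$ on $J_y\cap J_x$ and $T$ on $J_y\setminus J_x$, and let
\[
\mu'=(1+\eps)\mu_x+(1+1/\eps)e^{-2T}G^2\pi_y .
\]
As in Step 3, $(\mu',\alpha')$ is feasible for $y$. By \eqref{unc}, $\|\alpha'\|\le\|\alpha_x\|+\eps$. Moreover $e^{-2\eps}k_x\le k_y\le e^{2\eps}k_x$, so \eqref{cheap} gives $\int k_y\,d\mu'\le e^{5\eps}m_x$. Therefore $\Phi_y^*\le\Phi_y(\mu',\alpha')\le\Phi_x^*+8\eps$. By symmetry $\Phi_x^*\le\Phi_y^*+8\eps$, and so
\[
\Phi_y(\mu',\alpha')\le\Phi_y^*+16\eps .
\]
Let $p'$ be the probability measure proportional to $k_y\mu'$. Then $p'\ge e^{-7\eps}p_x$, so $\|p'-p_x\|_1\le14\eps$.

Feasibility says that $\theta\mapsto(H_j(\theta))_j$ is a contraction from a weighted $\ell_2$-space to a weighted $\ell_1$-space. By the Stein--Weiss theorem on interpolation with change of measures \cite{SW}, this property is preserved under geometric means of the weights. (If a measure has zero entries, add a small constant and pass to the limit.) Thus $(\sqrt{\mu'\mu_y},(\alpha'+\alpha_y)/2)$ is feasible for $y$. Since $\|\cdot\|$ is convex,
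\[
\Phi_y^*\le\log\sum_{\omega}\sqrt{p'(\omega)p_y(\omega)}+\tfrac12\big(\Phi_y(\mu',\alpha')+\Phi_y^*\big).
\]
So $\sum\sqrt{p'p_y}\ge e^{-8\eps}$, and the Cauchy--Schwarz inequality gives $\|p'-p_y\|_1\le2(1-e^{-16\eps})^{1/2}\le8\sqrt\eps$. Altogether $\|p_x-p_y\|_1\le0.09$.

\emph{Step 5: the partition.}
The coupling of Kleinberg and Tardos \cite{KT} provides random labels $\omega_x$ with laws $p_x$ such that $\mathbb P(\omega_x\ne\omega_y)\le\|p_x-p_y\|_1$ for all $x,y$. The first member of our partition is $X\cap B(o,\rho)$, with $\rho$ uniform in $[1,2]$. Among the remaining points, those with $\omega_x\notin\Omega_x$ become singletons, and the others are grouped by label. All diameters are at most $6$. A pair at distance at most $\eps/(KT)$ is separated with probability at most $\eps+6\eps+0.09<1/10$.
\end{proof}

\begin{cor}\label{sep}
Let $K>\chi(\F(M))$. Let $X\subset M$ be finite with $\diam X\le D$, let $0<\delta\le D$, and suppose that $\STD(\{y:d(y,X)\le\delta\})\le\gamma$. Then
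\[
\SEP(X)\le(2KD/\delta)^C\log^2(2\gamma).
\]
\end{cor}

\begin{proof}
Let $X'\subset X$ have diameter at most $D'\le D$, and put $r=\delta D'/(24D)$. Apply Proposition \ref{pietsch} to $X'$ with $r$, obtaining $s$, and then with $s/6$ in place of $r$, obtaining $s'$. The ratio $\sigma'=8D'/s'$ does not depend on $D'$, and is at most $(2KD/\delta)^C\log^2(2\gamma)$. By Lemma \ref{fam}, $X'$ has a random partition into sets of diameter at most $D'/2$ which separates $x,y$ with probability at most $\sigma'd(x,y)/D'$.

Apply this repeatedly, with $D'=D,D/2,\dots$. After $n$ steps the diameters are at most $2^{-n}D$, and $x,y$ have been separated with probability at most $2^n\sigma'd(x,y)/D$. Hence $\SEP(X)\le2\sigma'$.
\end{proof}

\section{A tree built from random cuts}

In this section we construct a random tree from a weighted family of sets, each lying in a cone above a marked point. No compatibility between the sets is assumed.

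\begin{prop}\label{poisson}
Let $Z$ be a finite metric space of diameter at most $r$, let $A\ge1$, let $\lambda:Z\to\mathbb R$ be $A$-Lipschitz, and put $H=r+\max\lambda-\min\lambda$. Consider finitely many sets $T_j\subset Z$, points $a_j\in Z$ and weights $w_j>0$ such that
\[
0<d(x,a_j)\le\lambda(x)-\lambda(a_j)\qquad(x\in T_j).
\]
Let $P\subset Z$ and $t:P\to(0,\infty)$. Suppose that for each $y\in P$:

\textup{(1)} for every $z\in Z$, the sets $T_j$ separating $y,z$ have total weight at most $A(d(y,z)+t(y))$;

\textup{(2)} for $t(y)\le D\le H$, the set $G_y(D)=\{j:y\in T_j,\ \lambda(y)-\lambda(a_j)\le D\}$ has total weight at least $D/A$.

\noindent Then there is a random dominating tree $\tau$ on $Z$, of diameter at most $2H$, with
\[
\E\,\tau(y,z)\le9A^4\big(d(y,z)+t(y)+t(z)\big)\qquad(y,z\in P).
\]
\end{prop}

\begin{proof}
Let each index $j$ arrive at the times of an independent Poisson process of rate $w_j$. A \emph{word} is a finite sequence of arrivals $(s,j)$ along which both the time $s$ and $\lambda(a_j)$ strictly increase. Its \emph{level} is $\lambda(a_j)$ for its last entry. The empty word has level $\min\lambda-r$.

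For a word $\alpha$, a time $s$ not earlier than its entries, and $x\in Z$, define a word $\alpha*_sx$ as follows. Start from $\alpha$, scan the arrivals after time $s$ in order, and append $(s',j)$ whenever $x\in T_j$ and $\lambda(a_j)$ exceeds the current level.

We declare the parent of the word $\alpha(s,j)$ to be $\alpha*_sa_j$. Its level is smaller than $\lambda(a_j)$, because $a_j\in T_i$ implies $\lambda(a_i)<\lambda(a_j)$. The words therefore form a tree rooted at the empty word. Every proper prefix of a word is a prefix of its parent. By induction on the level, every prefix of a word is one of its ancestors, where a word counts as its own ancestor. Attach each $x\in Z$, as a leaf of level $\lambda(x)$, to the word $\emptyset*_0x$. Give each edge the difference of levels as its length, and let $\tau$ be the resulting metric on $Z$. Its diameter is at most $2H$.

The relation $d(x,a)\le\lambda(x)-\lambda(a)$ is transitive. Going up from the leaf $x$, we see by induction that it holds with $a=a_j$ for every entry $(s,j)$ of every ancestor of $x$. This gives $\tau(x,y)\ge d(x,y)$ when the lowest common ancestor of $x,y$ is a nonempty word. Otherwise $\tau(x,y)\ge2r$. So $\tau$ is dominating.

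Fix distinct $y,z\in P$ and put $\delta=d(y,z)+t(y)+t(z)$. Let $g$ be $\min(\lambda(y),\lambda(z))$ minus the level of their lowest common ancestor. Then $g\le H$ and $\tau(y,z)=|\lambda(y)-\lambda(z)|+2g$.

Let $\delta\le D\le H$ and suppose that $g>D$. Almost surely an element of $G_z(D)$ arrives, so the words of $y$ and $z$ differ. Let $(s,j)$ be the first arrival appended to only one of them, say that of $y$, and let $\alpha$ be their common word before time $s$. Then $y\in T_j$ and $z\notin T_j$. With $D_j=\lambda(y)-\lambda(a_j)$, the following hold.
\begin{itemize}
\item No element of $G_y(D_j)$ arrives before $s$, since $(s,j)$ is appended.
\item No element of $G_z(D)$ arrives before $s$, since $\alpha$ is a common ancestor of $y$ and $z$.
\item Among the indices $i$ such that $i\in G_z(D)$ or $T_i$ separates $z,a_j$, the first to arrive after $s$ has the latter property. Otherwise $\alpha*_sa_j$ and $\alpha*_sz$ would have a common prefix of level at least $\lambda(z)-D$, and this prefix would be an ancestor of both $y$ and $z$.
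\end{itemize}
For given $(s,j)$, the first two events together have probability at most $e^{-s\max(D,D_j)/A}$, by (2). The third is independent of them. Since $d(z,a_j)+t(z)\le D_j+\delta$, it has probability at most $A^2(D_j+\delta)/D$, by (1) and (2). Counting the expected number of such arrivals, we get
\[
\mathbb P(g>D)\le\sum_{j:\,T_j\text{ separates }y,z}\frac{Aw_j}{\max(D,D_j)}\min\Big(1,\frac{A^2(D_j+\delta)}D\Big),
\]
where $D_j$ is computed from whichever of $y,z$ lies in $T_j$. Splitting at $D=\max(D_j,\delta)$ shows that the integral of the $j$th term over $D\ge\delta$ is at most $3A^3w_j$. By (1), $\E g\le\delta+3A^4\delta$, and the result follows.
\end{proof}

\section{From random partitions to random trees}

This section is devoted to the following theorem, in which $M$ is arbitrary.

\begin{thm}\label{trees}
If $K>\chi(\F(M))$ and $X\subset M$ is finite, then $\STD(X)\le(2K\SEP(X))^C$.
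\end{thm}

We decompose $X$ recursively along tree-like subsets, in the manner of the corona constructions of David and Semmes \cite{DS}. Each generation is detected by test functions which vary only on an annulus. Functions on nested annuli can be added, as in Kalton's decomposition \cite{Kal}, so \eqref{unc} bounds the average number of generations.

Put $\sigma=\SEP(X)$ and $\gamma=\STD(X)$, and assume $|X|\ge2$. Throughout the section, $a\lesssim b$ means $a\le(2K\sigma)^Cb$. Fix the family $(S_j,h_j)$ of Lemma \ref{cuts}. An \emph{edge} $e$ is a pair of distinct points of $X$. We denote its length by $|e|$, and fix one of its endpoints $x_e$.

By the minimax theorem, as in \cite{AKPW}, there are weights $\nu_e\ge0$, not all zero, such that
\begin{equation}\label{extremal}
\sum_e\nu_e\tau(e)\ge\gamma\sum_e\nu_e|e|\quad\text{for every dominating tree $\tau$ on }X.
\end{equation}
For $S\subset X$, let $E(S)$ be the set of edges contained in $S$, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and let $v(S)=\sum_{E(S)}\nu_e|e|$. Choose a set $Q_0$ which is minimal under inclusion subject to
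\[
v(Q_0)>0\quad\text{and}\quad 2\diam(Q_0)\,\nu(\partial Q_0)\le v(Q_0).
\]
This is possible because $X$ satisfies both conditions. Then
\begin{equation}\label{iso}
v(S)\le2\diam(S)\,\nu(\partial S)\qquad(S\subsetneq Q_0).
\end{equation}

\begin{defn}
A \emph{cell} is a pair $(Q,r)$ with $\emptyset\ne Q\subset Q_0$, $r>0$ and $\diam Q\le r\le\diam Q_0$.

A \emph{skeleton} of the cell consists of a nonempty set $P\subset Q$, a function $t:P\to(0,r]$, a number $\kappa\le1/2$ with $\kappa\gtrsim1$, and a random dominating tree $\tau$ on $P$ of diameter $\lesssim r$ such that $\E\tau(y,z)\lesssim d(y,z)+t(y)+t(z)$. Its \emph{gauge} is the $1$-Lipschitz function $\rho:Q\to(0,r]$ given by
\[
\rho(x)=\kappa\min_{y\in P}\big(t(y)+d(x,y)\big).
\]

Put $\xi=10^{-6}\sigma^{-2}$. A function $f:M\to[-r,r]$ is \emph{admissible at} $x\in Q$ if it is $1$-Lipschitz, vanishes outside $B(x,2r)$ and is constant on $B(x,10\xi\rho(x))$.
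\end{defn}

\begin{lem}\label{tests}
Fix a cell $(Q,r)$ and a gauge $\rho$. Let $u:M\to[0,r]$ be $1$-Lipschitz and vanish at distance more than $r$ from $Q$. There are random functions $f_x$, admissible at $x\in Q$, such that
\[
|h(u)|\lesssim\E|h(f_x)|+\E|h(f_{x'})|
\]
for every finitely supported measure $h$ and all $x,x'\in Q$ with $d(x,x')\ge\rho(x)$.
\end{lem}

\begin{proof}
Let $s_k=2^k/(800\sigma^2)$ for $k\in\mathbb Z$. Choose a parity at random. For each $k$ of that parity, take a $(2^k/8,s_k)$-family in $\{2^k\le\rho<2^{k+1}\}$, by Lemma \ref{fam}. Each point of $Q$ is covered with probability at least $1/4$.

For a member $U$ of the $k$th family, let $U^+$ be its closed $s_k/4$-neighbourhood in $M$. The sets $U^+$ are pairwise disjoint; for different $k$ this holds because $\rho$ is $1$-Lipschitz. Also $U^+\subset B(x,\rho(x)/4)$ for $x\in U$. Pick $z_U\in U$, and an $8/s_k$-Lipschitz function $\psi_U:M\to[0,1]$ equal to $1$ within $s_k/8$ of $U$ and to $0$ off $U^+$. The functions $\varphi_U=\psi_U\cdot(u-u(z_U))$ are $C\sigma^2$-Lipschitz and disjointly supported. So all their sums with coefficients in $\{-1,0,1\}$ are $C\sigma^2$-Lipschitz too.

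Let $f_x^1=u-\varphi_U$ if $x\in U$, and $f_x^1=0$ if $x$ is not covered. Let $f_x^2=\sum\pm\varphi_U$, with independent random signs, the sum being over those $U$ for which $U^+$ misses $B(x,\rho(x)/4)$. After division by $C\sigma^2$ both functions are admissible at $x$. Let $f_x$ be one of these two quotients, chosen at random.

Suppose that $x\in U$ and $d(x,x')\ge\rho(x)$. Then $\rho(x')\le2d(x,x')$, so $\varphi_U$ occurs in $f^2_{x'}$. Averaging over the signs,
\[
|h(u)|\le|h(f_x^1)|+|h(\varphi_U)|\le|h(f_x^1)|+\E_\pm|h(f_{x'}^2)| .
\]
It remains to take expectations.
\end{proof}

\begin{prop}\label{skeleton}
Let $\beta=108\sigma$, and let $(Q,r)$ be a cell with $v(Q)>0$ and $r\nu(\partial Q)\le\beta v(Q)$. There are a skeleton, with gauge $\rho$, and functions $f_e$ admissible at $x_e$, such that
\begin{equation}\label{detect}
v(Q)\lesssim\sum_{e\in E(Q),\ |e|>\rho(x_e)}\nu_e|e|+\sum_{e\in E(Q)}\nu_eN_e(f_e).
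\end{equation}
\end{prop}

\begin{proof}
Put $v=v(Q)$, $\sigma_1=504\sigma^2$ and $s=r/(32\sigma_1\beta)$. Suppose first that the edges longer than $s$ contribute at least $v/(32\sigma_1)$ to $v$. Take for $P$ a single point, $t=r$, $\kappa=s/(2r)$ and $f_e=0$. Then $\rho\le s$ and \eqref{detect} holds. From now on we assume that they contribute less.

\emph{Step 1: a family of paths.}
By Lemma \ref{fam} there are sets $U_i\subset Q$ of diameter at most $500\sigma^2s$, more than $5s$ apart, such that the edges with $x_e\in U=\bigcup U_i$ contribute at least $v/2$ to $v$. Let
\[
u=\min\big(s,(2s-d(\cdot,U))_+\big).
\]
Consider a set $S$ with $Q\cap\{u=s\}\subset S\subset Q\cap\{u>0\}$. It splits into the sets $S^i=S\cap\{d(\cdot,U_i)<2s\}$, which have diameter at most $\sigma_1s<r$ and are more than $s$ apart. An edge of $Q$ of length at most $s$ with $x_e\in U_i$ lies in $S^i$. So \eqref{iso} gives
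\[
\frac v4\le\sum_iv(S^i)\le2\sigma_1s\Big(\nu(\partial S\cap E(Q))+\nu(\partial Q)+\frac{2v}{32\sigma_1s}\Big).
\]
It follows that $\nu(\partial S\cap E(Q))\ge F:=v/(32\sigma_1s)$.

By the max-flow min-cut theorem, there is a measure of mass $F$ on the simple paths in $Q$ from $\{u=s\}$ to $\{u=0\}$ such that the paths through any edge $e$ have mass at most $\nu_e$. The integral of the length is at most $v$. So paths of total mass at least $F/2$ have length at most $Ls$, where $L=64\sigma_1$.

Arrange that the point $o$ of Lemma \ref{cuts} belongs to $Q$, and put $w_j=|h_j(u)|$. By \eqref{unc}, the sets $S_j$ separating $x,y$ have total weight at most $Kd(x,y)$. By \eqref{id}, on $Q$ we have $u-u(o)=u^+-u^-$, where $u^\pm=\sum_{\pm h_j(u)>0}w_j1_{S_j}$. Along each path, either $u^+$ decreases by at least $s/2$ or $u^-$ increases by at least $s/2$. Reversing paths if necessary, we obtain an index set $J$, a $K$-Lipschitz function
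\[
\lambda_0=\sum_{j\in J}w_j1_{S_j},
\]
and a family of paths, of mass at least $F/4$, each of length at most $Ls$, along which $\lambda_0$ decreases by at least $s/2$. From now on we use only these paths and only indices $j\in J$. Put
\[
c=\frac1{4L},\quad s_0=\frac s{8K},\quad\theta=\frac{c^2}{8K^2},\quad\lambda=\frac{48K}{c^2}\lambda_0,\quad\Lambda=\frac{48K^2}{c^2},
\]
so that $\lambda$ is $\Lambda$-Lipschitz.

\emph{Step 2: the marked points.}
Let $\pi_j=\sum_{e\in\partial S_j\cap E(Q)}\nu_e\delta_{x_e}$. Among the balls centred in $Q$ which carry more than half of $\pi_j$, choose one of least radius, and let $a_j$ be its centre. If $\pi_j=0$, let $a_j\in Q$ be arbitrary. Two balls which each carry more than half of $\pi_j$ must meet. Hence, for every $x\in Q$,
\begin{equation}\label{median}
\text{at least half of $\pi_j$ lies at distance at least $d(x,a_j)/2$ from $x$.}
\end{equation}
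For $x\in Q\setminus\{a_j\}$ let
\[
q_j(x)=\frac{\lambda(x)-\lambda(a_j)}{d(x,a_j)},\qquad\phi_j(x)=\min\big(1,(q_j(x)-1)_+\big),
\]
and put $\phi_j(a_j)=0$. We shall apply Proposition \ref{poisson} to the sets
\[
T_{j,\eta}=\{x\in S_j\cap Q:\phi_j(x)>\eta\},\qquad0\le\eta<1,
\]
with marked points $a_j$ and weights $w_j\,d\eta$. For each $j$ only finitely many different sets occur, and they satisfy the required cone condition.

\emph{Step 3: good vertices.}
Fix a path $y_0,\dots,y_n$. Write $e_i$ for the edge $y_iy_{i+1}$ and $p_i$ for the length of the path up to $y_i$. Let $m_i=\min(|e_i|,s_0)$. Call $i<n$ \emph{steep} if
\begin{equation}\label{steep}
\lambda_0(y_i)-\lambda_0(y_k)\ge c(p_k-p_i)\quad\text{for all }k>i.
\end{equation}
We argue as in the rising sun lemma. The sequence $\max_{k\ge i}(\lambda_0(y_k)+cp_k)$ decreases in total by at least $s/4$. From $i$ to $i+1$ it decreases only if $i$ is steep, and then by at most $K|e_i|$. So the edges with steep index have total length at least $2s_0$. Let $\mathcal S$ be the set of steep indices with $p_n-p_i\ge s_0$. Then $\sum_{\mathcal S}m_i\ge s_0$.

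Call $i\in\mathcal S$ \emph{good} if $y=y_i$ satisfies
\begin{gather}
\sum\Big\{\frac{w_j}{d(y,a_j)}:y\in S_j,\ d(y,a_j)>m_i,\ 0\le q_j(y)\le3\Big\}\le A,\label{g1}\\
\sum\big\{w_j:y\in S_j,\ d(y,a_j)\le D\big\}\le AD\quad\text{for all }D\ge m_i.\label{g2}
\end{gather}
We claim that for a suitable $A\lesssim1$,
\begin{equation}\label{many}
\sum_{i\text{ good}}m_i\ge s_0/2 .
\end{equation}
A set $S_j$ which meets the path separates either $o,y_0$ or the endpoints of some $e_i$. So these sets have total weight $W\le K(r+Ls)\lesssim s_0$.

Fix such a $j$, and consider the indices $i\in\mathcal S$ for which $j$ occurs in \eqref{g1}. Let $d^*$ be the largest value of $d(y_i,a_j)$ among them, attained at $i^*$. For all of them $0\le\lambda(y_i)-\lambda(a_j)\le3d^*$, so \eqref{steep} gives $|p_i-p_{i^*}|\le d^*/2$. Thus $d(y_i,a_j)\ge d^*/2$, and the disjoint intervals $[p_i,p_i+m_i)$ lie in an interval of length $2d^*$. Hence $\sum_im_i/d(y_i,a_j)\le4$. Summing over $j$, the indices which violate \eqref{g1} have $\sum m_i\le4W/A$.

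Next, for each such $j$ choose $i(j)\in\mathcal S$ minimizing $d(y_i,a_j)$, and form the measure $\sum w_j\delta_{p_{i(j)}}$ on $\mathbb R$. If $i\in\mathcal S$ and $d(y_i,a_j)\le D$, then $d(y_i,y_{i(j)})\le2D$, so $|p_i-p_{i(j)}|\le2KD/c$ by \eqref{steep}. If $i$ violates \eqref{g2}, the uncentred maximal function of this measure therefore exceeds $Ac/(4K)$ on $[p_i,p_i+m_i)$. By the weak type $(1,1)$ inequality, these indices have $\sum m_i\le8KW/(Ac)$. This proves \eqref{many}.

Let $y=y_i$ with $i$ good, and let $z\in Q$. The sets $T_{j,\eta}$ which separate $y,z$ have weight at most
\[
Kd(y,z)+\sum_{j:\,y\in S_j}w_j|\phi_j(y)-\phi_j(z)| .
\]
The terms with $d(y,a_j)\le m_i+2\Lambda d(y,z)$ are controlled by \eqref{g2}. For the others,
\[
|q_j(y)-q_j(z)|\le2\Lambda\, d(y,z)/d(y,a_j)<1.
\]
These terms therefore vanish unless $0\le q_j(y)\le3$, and are controlled by \eqref{g1}. We conclude that
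\begin{equation}\label{p1}
\text{the sets $T_{j,\eta}$ separating $y,z$ have weight}\lesssim d(y,z)+m_i .
\end{equation}

\emph{Step 4: the skeleton.}
Let $i$ be good, and let $D$ be \emph{dyadic}, meaning $D=2^{-k}s_0$ for an integer $k\ge0$. The \emph{window} $\mathcal W(i,D)$ is the set of edges $e_k$ with $0\le p_k-p_i<D$. Call $D$ \emph{critical} for $i$ if this window contains an edge longer than $\theta D$, or if
\[
\sum_{e\in\mathcal W(i,D)}\ \sum\big\{w_j:e\in\partial S_j,\ d(x_e,a_j)>\theta D\big\}\ge cD/4 .
\]
Let $t_i$ be the largest critical value. Every dyadic $D<|e_i|/\theta$ is critical, so $m_i\le t_i\le s_0$.

We claim that if $D$ is dyadic and not critical, then
\begin{equation}\label{p2}
\sum\big\{w_j:y_i\in S_j,\ \phi_j(y_i)=1,\ \lambda(y_i)-\lambda(a_j)\le3\Lambda D\big\}\ge cD/4 .
\end{equation}
Let $y_l$ be the last vertex of the window, so that $D\le p_l-p_i\le2D$. By \eqref{steep} and the definition of $\lambda_0$, the sets $S_j$ which contain $y_i$ but not $y_l$ have weight at least $cD$. Let $k$ be the largest index with $p_k-p_i\le cD/(2K)$. As $|e_k|\le\theta D$, we have $p_k-p_i\ge cD/(4K)$. Discard the sets which separate $y_i,y_k$; they have weight at most $cD/2$. Each remaining set has a boundary edge $e$ on the path between $y_k$ and $y_l$. After discarding a further weight less than $cD/4$, we may assume $d(x_e,a_j)\le\theta D$. Then $d(y_i,a_j)\le3D$ and
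\[
\lambda_0(y_i)-\lambda_0(a_j)\ge\frac{c^2D}{4K}-K\theta D=\frac{c^2D}{8K}.
\]
So $6D\le\lambda(y_i)-\lambda(a_j)\le3\Lambda D$ and $q_j(y_i)\ge2$. This proves \eqref{p2}.

Let $P$ be the set of all vertices with good index on all our paths. For $y\in P$, let $t(y)$ be the least value of $t_i$ over the good occurrences of $y$. Let $H\lesssim r$ be as in Proposition \ref{poisson} for $Z=Q$, and put $t'=\max(6\Lambda,2H/s_0)\,t$.

We check the hypotheses of that proposition for $t'$, with a constant $\lesssim1$. The first is \eqref{p1}. For the second, let $t'(y)\le D'\le H$, and let $D$ be the largest dyadic number not exceeding $D'/(3\Lambda)$. Then $D\ge2t(y)$ and $D\gtrsim D'$, so \eqref{p2} applies and gives the required bound. Since $t'\lesssim t$, we obtain a skeleton with data $P$, $t$ and $\kappa=\theta/6$. Let $\rho$ be its gauge.

\emph{Step 5: proof of \eqref{detect}.}
For $e\in E(Q)$ put
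\[
\omega(e)=|e|\,1_{\{|e|>\rho(x_e)\}}+\sum\big\{w_j:e\in\partial S_j,\ d(x_e,a_j)\ge2\rho(x_e)\big\}.
\]
Let $i$ be good on some path, let $D=t_i$ and let $\mathcal W=\mathcal W(i,D)$. For $e\in\mathcal W$ we have $\rho(x_e)\le\kappa(2D+|e|)$. Thus $|e|>\rho(x_e)$ if $|e|>\theta D$, and $2\rho(x_e)\le\theta D$ otherwise. Since $D$ is critical, it follows that $\omega(\mathcal W)\ge\theta D$. The length of $\mathcal W$ is at most $2D+\omega(\mathcal W)$, hence at most $3\omega(\mathcal W)/\theta$.

Take the window of the first good index, then that of the first good index whose edge is not yet covered, and so on. These windows are disjoint and contain all edges with good index. By \eqref{many}, the sum of $\omega$ along the path is at least $\theta s_0/6$. Integrating over the paths,
\begin{equation}\label{omega}
\sum_{e\in E(Q)}\nu_e\omega(e)\ge F\theta s_0/24\gtrsim v .
\end{equation}

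Now apply Lemma \ref{tests} to $u$ and $\rho$. If $d(x,a_j)\ge2\rho(x)$, then by \eqref{median} the inequality $w_j\lesssim\E|h_j(f_x)|+\E|h_j(f_{x'})|$ holds for all $x'$ in a set carrying at least half of $\pi_j$. Average over these $x'$ and integrate in $x$ to get
\[
w_j\,\pi_j\{x:d(x,a_j)\ge2\rho(x)\}\lesssim\int\E|h_j(f_x)|\,d\pi_j(x).
\]
The sum of the right-hand sides over $j$ is at most $\E\sum_{E(Q)}\nu_eN_e(f_{x_e})$. Together with \eqref{omega}, this gives \eqref{detect} for a suitable realization $f_e=f_{x_e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
We subdivide cells recursively, starting from $(Q_0,\diam Q_0)$. A cell with $v(Q)=0$ is not subdivided, and we equip it with a star centred at one of its points.

\emph{Subdividing a cell.}
Let $v(Q)>0$ and put $b(Q)=r\nu(\partial Q)$. If $b(Q)\le\beta v(Q)$, take the skeleton and the functions $f_e$ of Proposition \ref{skeleton}. Otherwise take for $P$ a single point, $t=r$, $\kappa=1/2$ and $f_e=0$.

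Choose $\zeta$ uniformly in $[0,1)$. Using $\SEP(X)\le\sigma$, partition each layer $\{2^{k+\zeta}\le\rho<2^{k+1+\zeta}\}$ at random into sets of diameter at most $\xi2^{k+\zeta}$. Do this independently of the tree of the skeleton. We obtain cells $(Q_i,r_i)$, where $r_i=\xi2^{k+\zeta}$ lies between $\xi\rho(x)/2$ and $\xi\rho(x)$ for all $x\in Q_i$. Pick $z_i\in Q_i$ and a point $y\in P$ attaining the minimum in $\rho(z_i)$. Join $z_i$ to $y$ by an edge of length $d(z_i,y)$. This yields a dominating tree $\tau'$ on the points $z_i$, of diameter $\lesssim r$.

Let $e\in E(Q)$, and let $m$ be the smaller value of $\rho$ at its endpoints. They are separated with probability at most $\min(1,4\sigma|e|/(\xi m))$. If they fall into distinct cells $Q_i,Q_l$, then $r_i+r_l\le\xi(2m+|e|)$, and the conditional expectation of $\tau'(z_i,z_l)$ is $\lesssim m+|e|$. By Markov's inequality we can fix a realization for which
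\begin{equation}\label{cost}
\sum\nu_e(r_i+r_l)\le27\sigma\, v(Q),\qquad\sum\nu_e\tau'(z_i,z_l)\lesssim v(Q),
\end{equation}
both sums being over the separated edges of $E(Q)$. In particular
\begin{equation}\label{bdry}
\sum_ib(Q_i)\le\tfrac12b(Q)+27\sigma\, v(Q).
\end{equation}
Since $r_i\le\xi r$, the recursion terminates.

\emph{Counting generations.}
Let $V$ and $\mathcal B$ be the sums of $v(Q)$ and of $b(Q)$ over all subdivided cells, and let $v_0=v(Q_0)$. As $b(Q_0)\le v_0/2$, \eqref{bdry} gives $\mathcal B\le v_0+54\sigma V$. So the cells with $b(Q)>\beta v(Q)$ contribute at most $V/2+v_0$ to $V$.

Fix $e\in E(Q_0)$ with $\nu_e>0$. Let $r^{(1)}>\dots>r^{(n)}$ be the scales of the $n=n(e)$ cells which contain $e$, and let $f^1,\dots,f^n$ be the corresponding functions $f_e$. For $k<n$, the function $f^k$ is constant on $B(x_e,10r^{(k+1)})$.

Every sum $\sum\pm f^k$ is $2$-Lipschitz. Indeed, let $d(p,x_e)\le d(q,x_e)$, and let $k$ be the first index with $f^k(p)\ne f^k(q)$. If $k<n$, then $d(q,x_e)>10r^{(k+1)}$, so the later functions vanish at $q$. They also vanish at $p$ unless $d(p,x_e)\le2r^{(k+1)}$, and in that case $\sum_{l>k}|f^l(p)|\le2r^{(k+1)}\le d(p,q)$.

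Apply \eqref{unc} to these sums and average over the signs. The inequalities of Cauchy--Schwarz and Khintchine give
\[
\sum_kN_e(f^k)\le\sqrt n\sum_{j:\,e\in\partial S_j}\Big(\sum_kh_j(f^k)^2\Big)^{1/2}\le CK\sqrt{n}\,|e| .
\]
Moreover, $|e|>\rho(x_e)$ can hold only in the last cell containing $e$. Now sum \eqref{detect} over the cells to which it applies. Since $V=\sum\nu_e|e|\,n(e)$,
\[
V/2-v_0\lesssim v_0+\sum_{e\in E(Q_0)}\nu_e|e|\sqrt{n(e)}\le v_0+\sqrt{v_0V}.
\]
Therefore $V\lesssim v_0$.

\emph{Conclusion.}
Build a dominating tree on each cell by gluing the trees of its subcells to $\tau'$ at the points $z_i$. By induction the tree of $(Q,r)$ has diameter $\lesssim r$; the constant does not grow, because $r_i\le\xi r$. By \eqref{cost}, the tree $\tau_0$ obtained on $Q_0$ satisfies $\sum_{E(Q_0)}\nu_e\tau_0(e)\lesssim V\lesssim v_0$.

Fix $a\in Q_0$. Delete the edges of $E(Q_0)$, and move to $a$ the endpoint in $Q_0$ of each edge of $\partial Q_0$. This gives weights $\nu'$ on $X'=(X\setminus Q_0)\cup\{a\}$ with
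\[
\sum\nu'_e|e|\le v(X)-v_0+\diam(Q_0)\nu(\partial Q_0)\le v(X)-v_0/2 .
\]
Since $\STD(X')\le\gamma$, some dominating tree $\tau_1$ on $X'$ satisfies $\sum\nu'_e\tau_1(e)\le\gamma(v(X)-v_0/2)+v_0$. Glue $\tau_0$ and $\tau_1$ at $a$. The edges of $\partial Q_0$ incur an additional cost $\lesssim\diam(Q_0)\nu(\partial Q_0)\le v_0$. By \eqref{extremal},
\[
\gamma\, v(X)\le\gamma\big(v(X)-v_0/2\big)+(2K\sigma)^Cv_0 .
\]
As $v_0>0$, this means that $\gamma\lesssim1$.
\end{proof}

\section{Lipschitz-free spaces isomorphic to Banach lattices}

We now combine Corollary \ref{sep} with Theorem \ref{trees}.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. If every bounded subset of the metric space $M$ has finite separation modulus, then
\[
\tfrac18\,\chi(\F(M))\le\STD(M)\le\big(2\chi(\F(M))\big)^C .
\]
In particular this holds for every finite and every uniformly discrete metric space.
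\end{thm}

\begin{proof}
The partition into singletons shows that a bounded uniformly discrete space has finite separation modulus. The first inequality is Proposition \ref{easy}.

For the second, let $K>\chi(\F(M))$ and put $\gamma(t)=\STD(B(0,t))$. By the hypothesis and Theorem \ref{trees}, $\gamma(t)<\infty$ for all $t$. Fix $D>0$, and let $D\le t<t+\delta\le2D$. Apply Corollary \ref{sep} and then Theorem \ref{trees} to the finite subsets of $B(0,t)$. Since any fixed power of $\log(2\gamma)$ is at most a constant times $\gamma^{1/2}$, we obtain
\[
\gamma(t)\le(2KD/\delta)^{C}\,\gamma(t+\delta)^{1/2}.
\]
Iterate this from $t=D$, with $\delta=D/2,D/4,\dots$. For every $n$,
\[
\gamma(D)\le\gamma(2D)^{2^{-n}}\prod_{i=1}^n\big(2^{i+1}K\big)^{C2^{1-i}} .
\]
As $n\to\infty$ the first factor tends to $1$, and the product stays below a fixed power of $2K$. The bound does not depend on $D$.
\end{proof}

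\begin{cor}\label{lattice}
Let $M$ be as in Theorem \ref{main}. The following are equivalent.

\textup{(1)} $\F(M)$ has local unconditional structure.

\textup{(2)} $\STD(M)<\infty$.

\textup{(3)} $\F(M)$ is an $\mathcal L_1$-space.

\textup{(4)} $\Lip_0(M)$ is isomorphic to a complemented subspace of a Banach lattice.

\noindent Moreover, every Banach lattice isomorphic to $\F(M)$ is lattice isomorphic to an $L_1$-space.
\end{cor}

\begin{proof}
A Banach space is an $\mathcal L_1$-space if and only if its dual is injective \cite{LR}. So Theorem \ref{main} and Proposition \ref{easy} give (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4). The implication (4)$\Rightarrow$(1) follows from the facts recalled in Section 2. Finally, a Banach lattice which is an $\mathcal L_1$-space is lattice isomorphic to an $L_1$-space \cite[Section 2]{HMST}.
\end{proof}

The free space of a uniformly discrete space has the Schur property \cite{Kal}, and $\ell_1$ is the only infinite-dimensional separable $L_1$-space with this property. We deduce the following.

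\begin{cor}
Let $M$ be a countably infinite uniformly discrete space, for instance an infinite finitely generated group with a word metric. If $\F(M)$ has an unconditional basis, or more generally is isomorphic to a Banach lattice, then $\F(M)$ is isomorphic to $\ell_1$ and $\STD(M)<\infty$.
\end{cor}

Theorem \ref{main} also converts lower bounds for tree embeddings into lower bounds for unconditional constants. Bounded degree expanders $G_n$ on $n$ vertices require distortion of order $\log n$ to embed into $L_1$ \cite{LLR}, and hence into random trees. So every basis of $\F(G_n)$ has unconditional constant at least a multiple of $(\log n)^{1/C}$.

Since the exponent in Theorem \ref{main} is absolute, the equivalences of Corollary \ref{lattice} extend further. It is enough that $M$ be the closure of a directed union of subsets $M_i$ which satisfy the hypothesis of the theorem, with $\F(M_i)$ uniformly complemented in $\F(M)$. Indeed, if $\chi(\F(M))<\infty$, the constants $\chi(\F(M_i))$ are then bounded, and so are the $\STD(M_i)$.

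For example, let $M$ be an infinite-dimensional compact convex subset of $\ell_2$ with the metric $\|x-y\|^\alpha$, $0<\alpha<1$. Its finite-dimensional closed convex subsets are $1$-Lipschitz retracts, so the remark applies. Kalton \cite{Kal} showed that $\F(M)$ is a separable dual space which is not isomorphic to $\ell_1$. By the Lewis--Stegall theorem \cite{LS} it is not an $\mathcal L_1$-space. Hence neither $\F(M)$ nor the H\"older space $\Lip_0(M)$ is isomorphic to a complemented subspace of a Banach lattice.

The hypothesis of Theorem \ref{main} was used only to know that $\gamma(t)$ is finite. For an arbitrary metric space, what remains open is whether local unconditional structure of $\F(M)$ forces the balls of $M$ to have finite separation modulus.

\end{document}
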